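\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sJ}{\mathsf{J}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Null controllability with critical coefficients]{The Parabolic $L^p$ Carleman Estimate and Null Controllability with Critical Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We factor the conjugated heat operator on a half-space and obtain an explicit Dirichlet Green's function. It yields parabolic $L^p$ Carleman estimates up to the boundary of a $C^2$ domain. With these we prove that the heat equation is null controllable, from any open set and in any time, when its drifts lie in $L^{n+2}_{t,x}$ and its potential lies in $L^{(n+2)/2}_{t,x}$ or in a mixed space with the same scaling. The exponents for the potential cannot be lowered.
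\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that the heat equation remains null controllable when its lower order coefficients have only scale-invariant integrability. Our tool is a Dirichlet Green's function for the conjugated heat operator. It comes from the factorization that Chung and Tzou \cite{CT} used for the conjugated Laplacian in a partial data inverse problem.

Throughout, $n\geq 2$ and $q_0=\frac{2(n+2)}{n}$. For $(k_0,k)\in\R\times\R^n$ put
\[
P_k=e^{k_0t+k\cdot x}(\partial_t-\Delta)e^{-k_0t-k\cdot x}.
\]

\begin{theorem}\label{green}
Suppose $k_n>0$, $|k|\le Kk_n$ and $|k_0|\le k_n^2/2$. There is an explicit operator $G$ on $\R\times\R^n_+$ such that $GP_kv=v$ for every smooth compactly supported $v$ vanishing on $\{x_n=0\}$, and
\[
\|G\|_{L^{q_0'}\to L^{q_0}}\le C(n,K).
\]
\end{theorem}

Now let $\Omega\subset\R^n$ be a bounded connected open set with $C^2$ boundary, let $\omega\subset\Omega$ be open and nonempty, and write $\Omega_T=(0,T)\times\Omega$. Let $P=\partial_t-\dv(a\nabla\,\cdot\,)$, where $a(t,x)$ is real and symmetric with
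\begin{equation}\label{a}
\Lambda^{-1}I\le a\le\Lambda I,\qquad |a(t,x)-a(\bar t,\bar x)|\le\Lambda\big(|x-\bar x|+|t-\bar t|^{1/3}\big).
\end{equation}
Fix a ball $\omega_0\Subset\omega$. By \cite[Lemma 1.1]{FI} there is $\psi\in C^2(\bar\Omega)$ with $\psi>0$ in $\Omega$, $\psi=0$ on $\partial\Omega$, and $\nabla\psi\ne0$ on $\bar\Omega\setminus\omega_0$. We use the weights
\begin{equation}\label{weight}
\phi=\tau e^{\beta\psi(x)}+k\cdot x+\theta(t),\qquad |k|\le\epsilon\tau,\quad|\theta'|\le\epsilon\tau^2,\quad|\theta''|\le\tau^3 .
\end{equation}

\begin{theorem}\label{carleman}
There are $\beta,\epsilon,\tau_0,C>0$ with the following property. If $\tau\ge\tau_0$, $\phi$ is as in \eqref{weight}, and $u\in L^2(0,T;H^1_0(\Omega))$ vanishes near $t=0$, near $t=T$ and on $(0,T)\times\omega_0$, then
\[
\|e^\phi u\|_{L^{q_0}}+\tau^{3/4}\|e^\phi u\|_{L^2}+\tau^{-1/4}\|e^\phi\nabla u\|_{L^2}\le C\|e^\phi Pu\|_{L^{q_0'}} .
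\]
\end{theorem}

Theorem \ref{full} below is a stronger version, with mixed norms and sources in divergence form. We apply it to
\[
Lu=Pu+b\cdot\nabla u+\dv(cu)+Vu ,
\]
where $b,c,V$ may be complex and satisfy one of two hypotheses:
\begin{itemize}
\item[(H1)] $b,c\in L^{n+2}(\Omega_T)$, and $V\in L^r(0,T;L^p(\Omega))$ with $1<r<\infty$ and $\frac2r+\frac np=2$;
\item[(H2)] $n\ge3$, and $|b|+|c|+|V|^{1/2}\le W_0(x)$ for some $W_0\in L^n(\Omega)$.
\end{itemize}
By a solution we mean a weak solution in $C_tL^2(\Omega)\cap L^2_tH^1_0(\Omega)$. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{a}, and either (H1) or (H2). There is $C>0$ such that for all $0\le t_0<t_1\le T$:
\begin{itemize}
\item[(a)] every solution of $Lu=0$ in $(t_0,t_1)\times\Omega$ satisfies
\[
\|u(t_1)\|_{L^2(\Omega)}\le Ce^{C/(t_1-t_0)}\|u\|_{L^2((t_0,t_1)\times\omega)};
\]
\item[(b)] for every $y_0\in L^2(\Omega)$ there is $g$ with $\|g\|_{L^2((t_0,t_1)\times\omega)}\le Ce^{C/(t_1-t_0)}\|y_0\|_{L^2}$ such that the solution of $Ly=\one_\omega g$, $y(t_0)=y_0$, satisfies $y(t_1)=0$.
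\end{itemize}
\end{theorem}

No smallness, sign or structural condition is placed on $b,c,V$. Hypothesis (H1) covers $V\in L^{(n+2)/2}(\Omega_T)$ and every $V\in L^r_tL^p_x$ with $\frac2r+\frac np<2$. Hypothesis (H2) covers time-independent $V\in L^{n/2}(\Omega)$ and $b,c\in L^n(\Omega)$. When $n=2$ we have $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^4(\Omega_T)$, so a diffusing scalar carried by any planar flow in the energy class is null controllable.

\begin{remark}
Part (a) is false for potentials with $\frac2r+\frac np>2$, and for time-independent potentials in $L^p$ with $p<n/2$; see the Appendix. We do not treat the endpoint spaces $L^1_tL^\infty_x$ and $L^\infty_tL^{n/2}_x$ for $V$, nor drifts in critical mixed spaces other than those above.
\end{remark}

We now place these results in the literature. Null controllability of the heat equation was proved by Lebeau--Robbiano \cite{LR} and, with bounded time-dependent coefficients, by Fursikov--Imanuvilov \cite{FI}. For bounded potentials see also the recent work \cite{ZZ}. Unbounded time-dependent coefficients have been handled by combining $L^2$ Carleman estimates with Sobolev embedding. In this way Imanuvilov--Yamamoto \cite{IY} allow drifts in $L^\infty_tL^p_x$ with $p>2n$ and potentials in $L^\infty_tL^p_x$ with $p>2n/3$, and Duyckaerts--Zhang--Zuazua \cite{DZZ} track the cost for potentials with $p\ge n$. These classes are subcritical and are contained in (H1). Inverse-square potentials lie outside our classes and are treated with weights built around the pole \cite{Erv}.

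Unique continuation, in contrast, is known at the critical exponents. The elliptic results are due to Jerison--Kenig \cite{JK}, Wolff \cite{Wol} and Koch--Tataru \cite{KT1}. The parabolic ones are due to Sogge \cite{Sog}, Escauriaza--Vega \cite{EV} and Koch--Tataru \cite{KT3}. They rest on interior $L^p$ Carleman estimates, whereas an observability inequality must also bound the solution near $\partial\Omega$.

For elliptic operators, $L^p$ Carleman estimates with boundary conditions were obtained in \cite{CT} and by Dehman--Ervedoza--Thabouti \cite{DET}. Caro--Ervedoza--Thabouti \cite{CET} quantified Wolff's argument. Le Balc'h--Thabouti \cite{LT} have recently applied elliptic $L^p$ estimates near the boundary to controllability and stabilization. The usual route from an elliptic estimate to the heat equation is a spectral inequality, which requires a time-independent self-adjoint operator. To our knowledge, null controllability with time-dependent critical coefficients was open, even for $b=c=0$.

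Let us outline the proof. As in \cite{CT}, the conjugated operator is the product of an elliptic factor $J$, inverted by a heat flow in the normal variable, and a factor $Q$ that carries the characteristic set. The boundary condition is imposed by placing the indicator function $\one_+$ of the half-space between the two inverses:
\[
G=Q^{-1}\one_+J^{-1}.
\]
This is the parabolic analogue of the transpose of the parametrix in \cite{CT}. The symbols of $J$ and $Q$ are not smooth. We therefore estimate $G$ in $L^2$-based spaces adapted to the symbol, in the manner of \cite{HT,Hab}. The Stein--Tomas theorem embeds these spaces in $L^p$ with some room to spare, and this room is what lets $\one_+$ act boundedly. We reach curved boundaries and variable coefficients by convexifying the weight and freezing coefficients on small boxes, as in \cite{KT1,DET}.

Critical drifts are absorbed by Wolff's method \cite{Wol}, used for parabolic equations in \cite{KT3}: one tilts the weight by a linear function that depends on the solution. The tilted weight is not constant on $\partial\Omega$. This causes no difficulty, because the construction of $G$ needs only a weight transversal to the boundary.

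Section \ref{s:spaces} fixes the norms. Section \ref{s:heat} contains the factorization and the heat flow, and Section \ref{s:green} the Green's function. The Carleman estimates are proved in Section \ref{s:carleman} and Theorem \ref{main} in Section \ref{s:control}.

\section{Function Spaces}\label{s:spaces}

\subsection{Norms}
Functions are extended by zero to $\R^{1+n}$, and $\|\cdot\|_2$ is the norm of $L^2(\R^{1+n})$. We call the following spaces \emph{admissible}:
\[
L^q_tL^m_x\quad\Big(2<q<\infty,\ \ \frac2q+\frac nm=\frac n2\Big),\qquad\qquad L^{\frac{2n}{n-2}}_xL^2_t\quad(n\ge3).
\]
Fix two admissible spaces $X_0,X_1$ and put $X=X_0\cap X_1$. For parameters $\lambda>0$ and $\gamma\ge1$ define
\begin{align*}
\|u\|_A&=\|u\|_X+\lambda\gamma^{-1}\|u\|_2,\\
\|U\|_B&=\inf_{U=U_1+U_2}\big(\|U_1\|_2+\lambda^{-1}\|U_2\|_{X_0}\big)+\gamma^{-1}\|U\|_2 .
\end{align*}
Up to absolute constants, the dual norms are
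\begin{equation}\label{dual}
\begin{split}
\|f\|_{A'}&\approx\inf_{f=f_1+f_2}\big(\|f_1\|_{X'}+\gamma\lambda^{-1}\|f_2\|_2\big),\\
\|F\|_{B'}&\approx\inf_{F=F_1+F_2}\big(\|F_1\|_2+\lambda\|F_1\|_{X_0'}+\gamma\|F_2\|_2\big).
\end{split}
\end{equation}
All four norms are monotone in the absolute value of the function. For a weight $\phi$ and a set $S$ we write
\[
N_\phi(u;S)=\|\one_Se^\phi u\|_A+\|\one_Se^\phi\nabla u\|_B,\qquad N'_\phi(f,F;S)=\|\one_Se^\phi f\|_{A'}+\|\one_Se^\phi F\|_{B'},
\]
and we omit $S$ when it is the whole space. Put $D_\lambda u=\lambda|u|+|\nabla u|$. The definitions give
\begin{equation}\label{basic}
\begin{gathered}
\|e^\phi D_\lambda u\|_2\le\gamma N_\phi(u),\qquad N'_\phi(f,F)\le C\gamma\big\|e^\phi(\lambda^{-1}|f|+|F|)\big\|_2,\\
\|F\|_{A'}\le\lambda^{-1}\|F\|_{B'} .
\end{gathered}
\end{equation}
The last inequality is dual to $\|g\|_B\le\lambda^{-1}\|g\|_A$.

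\begin{lemma}\label{glue}
Let $E_j$ be sets with overlap at most $N$, and let $g_j$ vanish outside $E_j$. Then $\|\sum g_j\|^2\le CN\sum\|g_j\|^2$ in $A$ and in $B$, and $\sum\|\one_{E_j}f\|^2\le CN\|f\|^2$ in $A'$ and in $B'$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
All exponents in an admissible space are at least $2$. Minkowski's inequality thus gives $\|(\sum|g_j|^2)^{1/2}\|^2\le\sum\|g_j\|^2$ in these spaces and in $L^2$. This passes to sums and intersections with an absolute constant. Since $|\sum g_j|^2\le N\sum|g_j|^2$, the first claim follows. The second is its dual.
\end{proof}

\subsection{The coefficients}\label{ss:coef}
In the proof of Theorem \ref{main} we make the following choices.
\begin{itemize}
\item Under (H1): $X_0=L^{q_0}$, $X_1=L^{2r'}_tL^{2p'}_x$, $d=n+2$ and $z=(t,x)$.
\item Under (H2): $X_0=X_1=L^{2n/(n-2)}_xL^2_t$, $d=n$ and $z=x$.
\end{itemize}
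In both cases $X_0$, $L^2$ and $X_0'$ are the Lebesgue spaces in the variable $z$ with exponents $\frac{2d}{d-2}$, $2$ and $\frac{2d}{d+2}$. Under (H2) their elements take values in $L^2_t$.

By truncation and H\"older's inequality, for each $\eta>0$ there are $M$ and splittings $b=b^\flat+b^\sharp$, $c=c^\flat+c^\sharp$, $V=V^\flat+V^\sharp$ such that
\begin{equation}\label{split}
\begin{gathered}
|b^\flat|+|c^\flat|+|V^\flat|\le M,\qquad \|V^\sharp g\|_{X_1'}\le\eta\|g\|_{X_1},\\
|b^\sharp|+|c^\sharp|\le W(z),\qquad\|W\|_{L^d}\le\eta .
\end{gathered}
\end{equation}
The energy space embeds in $X$. With \eqref{split}, the standard energy method \cite[Chapter III]{LSU} then shows that the Cauchy--Dirichlet problem for $L$ is well posed, and that solutions of $Lu=0$ obey
\begin{equation}\label{energy}
\|u(t)\|_{L^2(\Omega)}\le C\|u(\bar t)\|_{L^2(\Omega)},\qquad \bar t\le t .
\end{equation}

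\section{Factorization and Heat Flow}\label{s:heat}

In this section and in \S\ref{ss:model} we take $\lambda=1$ and assume
\begin{equation}\label{k}
K^{-1}\le k_n\le|k|\le K,\qquad|k_0|\le k_n^2/2 .
\end{equation}
Constants depend only on $n$, $K$, $X_0$ and $X_1$. Let $\zeta=(\sigma,\xi)$ be dual to $(t,x)$. Put $\zeta'=(\sigma,\xi')$ and $\langle\zeta\rangle=(1+|\sigma|+|\xi|^2)^{1/2}$. A hat denotes the Fourier transform in all variables, and a tilde the transform in $(t,x')$.

The symbol of $P_k$ is
\[
\sP=i(\sigma+2k\cdot\xi)+|\xi|^2-\rho^2,\qquad\rho^2=|k|^2+k_0\approx1 .
\]
Define $\kappa(\zeta')$ by
\[
\kappa^2=i(\sigma+2k'\cdot\xi')+|\xi'|^2-|k'|^2-k_0,\qquad\re\kappa\ge0 .
\]
Then $P_k=\kappa^2-(\partial_n-k_n)^2=JQ$, where
\[
J=\kappa+k_n-\partial_n,\qquad Q=\kappa-k_n+\partial_n .
\]
We denote the symbols of these operators by $\sJ$ and $\sQ$.

Since $\re(\kappa^2)\ge-C$, we have $1+\re\kappa\approx1+|\kappa|\approx(1+|\sigma|+|\xi'|^2)^{1/2}$. Both $|\sJ|$ and $1+|\sQ|$ dominate $1+\re\kappa$. They therefore dominate $|\kappa|$, and then also $|\xi_n|$. Hence
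\begin{equation}\label{symbols}
|\sJ|\approx\langle\zeta\rangle,\qquad|\sQ|\approx\mu\langle\zeta\rangle,\qquad\text{where }\mu:=\min(1,|\sQ|).
\end{equation}
In particular the set $\{\mu<1\}$ is bounded, and $|\sP|\approx\mu$ on it. The set
\[
\mathcal L=\{\zeta':\re\kappa\le k_n+1\}
\]
is also bounded, and $\mu=1$ when $\zeta'\notin\mathcal L$.

For $s\in(\frac12,1)$ put $\|v\|_H=\|\mu^s\langle\zeta\rangle\hat v\|_2$. The set $\{\mu\le\delta\}$ has measure $O(\delta^2)$ for $\delta<1$, so a finite $H$ norm implies $\hat v\in L^1+L^2$.

\begin{lemma}\label{embed}
There is $s\in(\frac12,1)$ such that $\|v\|_X+\|(\nabla-k)v\|_{L^2+X_0}\le C\|v\|_H$.
\end{lemma}

\begin{proof}
Let $Y$ be admissible. We first note that
\begin{equation}\label{sob}
\|v\|_Y\le C\|\langle\zeta\rangle\hat v\|_2 .
\end{equation}
For $Y=L^q_tL^m_x$, apply Sobolev's inequality in $x$ and then in $t$, and use $|\sigma|^{1/2-1/q}|\xi|^{2/q}\le\langle\zeta\rangle$. For $Y=L^m_xL^2_t$, use $\|v\|_Y\le\|v\|_{L^2_tL^m_x}\le C\|\nabla v\|_2$.

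Next suppose that $\hat v$ is supported in $\{|\sP|\le\delta\}$, with $\delta$ small. We claim that
\begin{equation}\label{gain}
\|v\|_Y\le C\delta^{s_Y}\|v\|_2\qquad\text{for some }s_Y>\tfrac12 .
\end{equation}
Let $m_0=\frac{2(n+1)}{n-1}$. Suppose $g(x)$ has Fourier support in the shell $||\xi|^2-\rho^2|\le\delta$. The Stein--Tomas theorem \cite[Chapter IX]{Ste}, integrated in the radius, gives $\|g\|_{L^{m_0}}\le C\delta^{1/2}\|g\|_{L^2}$. By Bernstein's inequality for $m>m_0$ and H\"older's for $m<m_0$,
\[
\|g\|_{L^m}\le C\delta^{\frac12\min(1,(n+1)\vartheta)}\|g\|_{L^2},\qquad\vartheta=\tfrac12-\tfrac1m .
\]

Let $Y=L^q_tL^m_x$, so that $1/q=n\vartheta/2$ and $0<\vartheta<1/n$. The function $v(t,x+2kt)$ has the same $Y$ and $L^2$ norms as $v$. Its Fourier transform is supported where $|\sigma|\le\delta$ and $\xi$ is in the shell. Bernstein's inequality in $t$ contributes a factor $\delta^{1/2-1/q}$. So \eqref{gain} holds with $s_Y=\frac12+\frac12\min(1-n\vartheta,\vartheta)$.

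Let $Y=L^m_xL^2_t$ with $m=\frac{2n}{n-2}>m_0$. For fixed $\sigma$, the frequency $\xi$ lies in the part of the shell where $|\sigma+2k\cdot\xi|\le\delta$. This part has measure $O(\delta^2)$, because $n\ge3$. A function $g(x)$ with such Fourier support satisfies $\|g\|_{L^\infty}\le C\delta\|g\|_{L^2}$. Interpolating with the $L^{m_0}$ bound gives an exponent larger than $\frac12$ in $L^m$. Plancherel's theorem in $t$ and Minkowski's inequality then give \eqref{gain}.

Choose $s\in(\frac12,1)$ smaller than $s_{X_0}$ and $s_{X_1}$, and decompose $\hat v$ dyadically according to the size of $\mu$. Summing \eqref{gain} over the pieces with $\mu$ small, and using \eqref{sob} for the rest, we get $\|v\|_X\le C\|v\|_H$. Finally, the part of $(\nabla-k)v$ with frequencies in $\{\mu=1\}$ is bounded in $L^2$ by $C\|v\|_H$. The remaining part has bounded frequency, so its $H$ norm is at most $C\|v\|_H$.
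\end{proof}

We fix this $s$ from now on. The Fourier multiplier $J^{-1}$ is the heat flow coming in from $x_n=+\infty$:
\begin{equation}\label{flow}
(J^{-1}g)^\sim(\zeta',x_n)=\int_{x_n}^\infty e^{-(\kappa+k_n)(y-x_n)}\tilde g(\zeta',y)\,dy .
\end{equation}
By a \emph{slab} we mean a set of the form $\{x_n\in I\}$, where $I\subset[0,\infty)$ is an interval. Its width is $|I|$.

\begin{lemma}\label{Jinv}
Let $w=J^{-1}(f+(\nabla-k)\cdot F)$. Then
\[
\|\mu^{-s}\hat w\|_2\le C\big(\|f\|_{X'}+\|F\|_2+\|F\|_{X_0'}\big).
\]
If $f$ and $F$ are supported in a slab of width at most $K\gamma^2$, then also
\[
\|w\|_2+\|\tilde w\|_{L^2(\mathcal L;L^1_{x_n})}\le C\gamma\big(\|f\|_2+\|F\|_2\big).
\]
\end{lemma}

\begin{proof}
The dual of Lemma \ref{embed} reads $\|\mu^{-s}\langle\zeta\rangle^{-1}\hat f\|_2\le C\|f\|_{X'}$. By \eqref{symbols}, this handles $f$ in the first estimate. It also handles $F$ on the bounded set $\{\mu<1\}$. On $\{\mu=1\}$ we use that $|i\xi-k|/|\sJ|$ is bounded.

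The bound for $\|w\|_2$ follows from \eqref{symbols}. By \eqref{flow}, $J^{-1}$ has norm at most $1/k_n$ on $L^1_{x_n}$ for each $\zeta'$. Moreover $\partial_nJ^{-1}=(\kappa+k_n)J^{-1}-1$. So for $\zeta'\in\mathcal L$ we have $\|\tilde w\|_{L^1_{x_n}}\le C(\|\tilde f\|_{L^1_{x_n}}+\|\tilde F\|_{L^1_{x_n}})$. Now apply the Cauchy--Schwarz inequality across the slab and Plancherel's theorem.
\end{proof}

\section{The Green's Function on the Half-Space}\label{s:green}

\subsection{The model operator}\label{ss:model}
Let $\one_+$ be the indicator function of $\{x_n>0\}$, let $Q^{-1}$ be the multiplier $1/\sQ$, and set
\[
G=Q^{-1}\one_+J^{-1}.
\]
For each $\xi'$, the equation $\re\kappa=k_n$ has at most two solutions $\sigma$. Thus $\alpha:=\kappa-k_n$ has nonzero real part for almost every $\zeta'$. We begin by estimating $Q^{-1}\one_+$ at such a frequency. In the next lemma all functions depend on $x_n$ or $\xi_n$ alone.

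\begin{lemma}\label{ode}
Let $\re\alpha\ne0$, $\sQ=\alpha+i\xi_n$ and $\mu=\min(1,|\sQ|)$. For $w\in L^2(\R)$ let $v=(\partial_n+\alpha)^{-1}\one_+w$. Then, with $C$ depending only on $s$,
\[
\|v\|_{L^\infty(\R_+)}+\|\mu^{s-1}\sQ\hat v\|_{L^2}\le C\min\big(\|\mu^{-s}\hat w\|_{L^2},\ \|w\|_{L^1}+\|w\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Since $-1<2s-2<0$, we have, uniformly in $\alpha$,
\begin{equation}\label{int}
\int_{\mu<1}\mu^{2s-2}\,d\xi_n+\int_\R\mu^{2s}|\sQ|^{-2}\,d\xi_n\le C .
\end{equation}
The convolution kernel of $(\partial_n+\alpha)^{-1}$ is bounded by $1$, so $|v|\le\|w\|_{L^1}$. Also $\sQ\hat v=\widehat{\one_+w}$ is bounded in $L^\infty$ by $C\|w\|_{L^1}$ and in $L^2$ by $C\|w\|_{L^2}$. With \eqref{int}, this proves the bound by the second entry of the minimum.

For the first entry, put $v_0=(\partial_n+\alpha)^{-1}w$. By \eqref{int},
\[
\|v_0\|_{L^\infty}\le C\|\hat w/\sQ\|_{L^1}\le C\|\mu^{-s}\hat w\|_{L^2}.
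\]
On $\R_+$ the difference $v-v_0$ is a square integrable multiple of $e^{-\alpha x_n}$. If $\re\alpha<0$ it vanishes. If $\re\alpha>0$ then $v(0)=0$, so it equals $-v_0(0)e^{-\alpha x_n}$. In both cases $|v|\le2\|v_0\|_{L^\infty}$ on $\R_+$.

Finally,
\[
\mu^{2s-2}\approx\max\big(1,\min(|\re\alpha|^{2s-2},|\xi_n+\im\alpha|^{2s-2})\big).
\]
Constants and $|\xi_n+\im\alpha|^{2s-2}$ are Muckenhoupt $A_1$ weights, and $A_1$ is stable under maxima and minima. So $\mu^{2s-2}$ is an $A_2$ weight, uniformly in $\alpha$. On the Fourier side, $\one_+$ is a combination of the identity and the Hilbert transform, which is bounded on $L^2$ with an $A_2$ weight \cite{HMW}. Therefore
\[
\|\mu^{s-1}\widehat{\one_+w}\|_{L^2}\le C\|\mu^{s-1}\hat w\|_{L^2}\le C\|\mu^{-s}\hat w\|_{L^2}.\qedhere
\]
\end{proof}

\begin{prop}\label{Gprop}
Let $f\in A'$ and $F\in B'$ have compact support in $\{x_n\ge0\}$, and put $g=f+(\nabla-k)\cdot F$.
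\begin{itemize}
\item[(a)] If $v\in L^2(\R;H^1_0(\R^n_+))$ has compact support and $P_kv=g$ in $\R\times\R^n_+$, then $v=Gg$.
\item[(b)] $\|Gf\|_X\le C\|f\|_{X'}$.
\item[(c)] If $S,S'$ are slabs of width at most $K\gamma^2$, and $f,F$ vanish outside $S'$, then
\[
\|\one_SGg\|_A+\|\one_S(\nabla-k)Gg\|_B\le C\big(\|f\|_{A'}+\|F\|_{B'}\big).
\]
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $w=J^{-1}g$, which is in $L^2$ by Lemma \ref{Jinv} and \eqref{dual}. For almost every $\zeta'$, the function $Q\tilde v-\tilde w$ is in $L^2(\R_+)$ and is annihilated there by $J$. The null solutions of $J$ are the multiples of $e^{(\kappa+k_n)x_n}$, which grows. So $Q\tilde v=\tilde w$ on $\R_+$. By the Dirichlet condition, the zero extension of $\tilde v$ lies in $H^1(\R)$. Hence $Q\tilde v=\one_+\tilde w$ on all of $\R$, that is, $v=Gg$.

(b), (c) For $w\in L^2$ let $v=Q^{-1}\one_+w$. We claim that
\begin{equation}\label{claim}
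\|v\|_H+\gamma^{-1}\|\one_SD_1v\|_2\le C\min\big(\|\mu^{-s}\hat w\|_2,\ \|w\|_2+\|\tilde w\|_{L^2(\mathcal L;L^1_{x_n})}\big).
\end{equation}
For $\zeta'\notin\mathcal L$ we have $|\sQ|\approx\langle\zeta\rangle$. These frequencies thus contribute at most $C\|w\|_2$ to the left side.

For $\zeta'\in\mathcal L$ we apply Lemma \ref{ode}. It controls the contribution to $\|v\|_H$, since $\mu^s\langle\zeta\rangle\approx\mu^{s-1}|\sQ|$. On $\R_+$ we have $\partial_n\tilde v=\tilde w-\alpha\tilde v$, and $\alpha$ and $\xi'$ are bounded on $\mathcal L$. So the $L^2$ norms of $\tilde v$, $\xi'\tilde v$ and $\partial_n\tilde v$ across the slab are at most $C\gamma\|\tilde v\|_{L^\infty(\R_+)}+\|\tilde w\|_{L^2}$. Squaring and integrating in $\zeta'$ proves \eqref{claim}.

Part (b) follows from \eqref{claim} and Lemmas \ref{embed} and \ref{Jinv}. For (c), split $f$ and $F$ as in \eqref{dual}, with all pieces vanishing where $f$ and $F$ do. Use the first estimate of Lemma \ref{Jinv} for $(f_1,F_1)$ and the second for $(f_2,F_2)$. Then apply \eqref{claim} and Lemma \ref{embed}.
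\end{proof}

Theorem \ref{green} follows from (a) and (b), with $X_0=X_1=L^{q_0}$, by parabolic scaling.

\subsection{Constant coefficients}
We now allow any $\lambda>0$. Put $\ell=\gamma^2/\lambda$ and $S_j=\{j\ell\le x_n<(j+1)\ell\}$ for $j\ge0$. We call $(u,f,F)$ a \emph{half-space solution} if all three have compact support in $\{x_n\ge0\}$, $u\in L^2(\R;H^1_0(\R^n_+))$, $f\in A'$, $F\in B'$, and $Pu=f+\dv F$ in $\R\times\R^n_+$.

\begin{prop}\label{linear}
There are $\epsilon_0,C>0$, depending only on $n,\Lambda,X_0,X_1$, with the following property. Let $a$ be constant, and let $\phi$ be affine with
\[
|\partial_t\phi|\le\epsilon_0\lambda^2,\qquad|\nabla\phi-\lambda_1e_n|\le\epsilon_0\lambda\quad\text{for some }\lambda_1\in[\lambda,3\lambda].
\]
Then every half-space solution satisfies $N_\phi(u;S_j)\le C\sum_iN'_\phi(f,F;S_i)$ for all $j$.
\end{prop}

\begin{proof}
Under the dilation $(t,x)\mapsto(\lambda^2t,\lambda x)$ all the norms change by the same factor, and $\lambda$ becomes $1$. By Gram--Schmidt, choose a matrix $R$ with $RaR^T=I$ whose last row is $a_{nn}^{-1/2}e_n$. The map $x\mapsto Rx$ preserves the half-space, turns $P$ into $\partial_t-\Delta$, and turns each $S_j$ into a slab of comparable width. The new normal component of the gradient of the weight is $a_{nn}^{-1/2}\nabla\phi\cdot ae_n$. So \eqref{k} holds if $\epsilon_0$ is small.

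In the new coordinates $v=e^\phi u$ solves $P_kv=e^\phi f+(\nabla-k)\cdot e^\phi F$, and $e^\phi\nabla u=(\nabla-k)v$. Represent $v$ by Proposition \ref{Gprop}(a), split $f$ and $F$ over the slabs, and apply (c).
\end{proof}

\section{Carleman Estimates}\label{s:carleman}

\subsection{Estimates in a single chart}
Let $1\le\beta\le\lambda$ and $\gamma=(\lambda/\beta)^{1/4}$, so that $\ell^{-2}=\beta\lambda$. Let $I$ be an interval and $D\subset\{x_n\ge0\}$ a bounded convex set. On $I\times D$ consider a $C^2$ weight $\phi=h(x_n)+\phi_1(x)+\theta(t)$ with
\begin{equation}\label{local}
\begin{gathered}
\lambda\le h'\le3\lambda,\qquad\beta\lambda\le h''\le3\beta\lambda,\\
|\nabla\phi_1|\le\epsilon_0\lambda,\quad|\nabla^2\phi_1|\le\lambda,\qquad|\theta'|\le\epsilon_0\lambda^2,\quad|\theta''|\le\lambda^3 .
\end{gathered}
\end{equation}
In this subsection half-space solutions are supported in $I\times D$. Constants depend only on $n,\Lambda,X_0,X_1$. In particular they do not depend on $\beta$.

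\begin{lemma}\label{convex}
If $a$ is constant and $\phi_1,\theta$ are affine, then $N_\phi(u)\le CN'_\phi(f,F)$.
\end{lemma}

\begin{proof}
For each $S_j$ that meets $I\times D$, let $\phi^j$ be obtained from $\phi$ by replacing $h$ with its tangent line at a point of the intersection. By \eqref{local}, within $I\times D$ we have
\[
\phi-\phi^j\le\tfrac32\ \text{ on }S_j,\qquad\phi-\phi^j\ge\tfrac12(|i-j|-1)_+^2\ \text{ on }S_i .
\]
Proposition \ref{linear} for the weight $\phi^j$ therefore gives
\[
N_\phi(u;S_j)\le C\sum_ie^{-(|i-j|-1)_+^2/2}N'_\phi(f,F;S_i).
\]
Take the $\ell^2$ norm in $j$, and use Young's inequality and Lemma \ref{glue}.
\end{proof}

\begin{prop}\label{chart}
There is $\beta_0\geq1$ such that if $\beta\ge\beta_0$, $a$ satisfies \eqref{a} on $I\times D$, and $\phi$ satisfies \eqref{local}, then every half-space solution obeys $N_\phi(u)\le CN'_\phi(f,F)$.
\end{prop}

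\begin{proof}
Cover $\R^{1+n}$ by boxes $R_j$ of side $\lambda^{-3/2}$ in $t$ and $\lambda^{-1/2}$ in $x$, with bounded overlap. Take a subordinate partition of unity with $|\partial_t\chi_j|\le C\lambda^{3/2}$ and $|\nabla\chi_j|\le C\lambda^{1/2}$.

In each box that meets $I\times D$, choose a point of the intersection. Let $a_j$ be the value of $a$ at that point. Let $\phi_j$ be obtained from $\phi$ by linearizing $\phi_1$ and $\theta$ there. On $R_j\cap(I\times D)$,
\[
|\phi-\phi_j|\le C,\qquad|a-a_j|\le C\lambda^{-1/2}.
\]
We have $\partial_t(\chi_ju)-\dv(a_j\nabla(\chi_ju))=f_j+\dv F_j$, where
\begin{align*}
f_j&=\chi_jf-F\cdot\nabla\chi_j+\big(u\,\partial_t\chi_j-a\nabla u\cdot\nabla\chi_j\big),\\
F_j&=\chi_jF+\big(\chi_j(a-a_j)\nabla u-u\,a_j\nabla\chi_j\big).
\end{align*}
The bracket in $f_j$ is bounded by $C\lambda^{1/2}D_\lambda u$, and the bracket in $F_j$ by $C\lambda^{-1/2}D_\lambda u$. Lemma \ref{convex} for $a_j$ and $\phi_j$, together with \eqref{basic}, gives
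\[
N_\phi(\chi_ju)\le CN'_\phi(f,F;R_j)+C\gamma\lambda^{-1/2}\|\one_{R_j}e^\phi D_\lambda u\|_2 .
\]
Since $u=\sum\chi_ju$ and $\nabla u=\sum\nabla(\chi_ju)$, Lemma \ref{glue} yields
\[
N_\phi(u)\le CN'_\phi(f,F)+C\gamma\lambda^{-1/2}\|e^\phi D_\lambda u\|_2 .
\]
The right side is finite. By \eqref{basic}, its last term is at most $C\gamma^2\lambda^{-1/2}N_\phi(u)=C\beta^{-1/2}N_\phi(u)$. This is absorbed when $\beta$ is large.
\end{proof}

\subsection{General domains}
From now on the norms are taken with $\lambda=\tau$ and $\gamma=\tau^{1/4}$. The next result contains Theorem \ref{carleman}.

\begin{theorem}\label{full}
There are $\beta,\tau_0,C\geq 1$ and $\epsilon\in(0,1)$, depending only on $\Omega,\psi,\omega_0,\Lambda,X_0,X_1$, with the following property. Let $I\subset(0,T)$ be an interval, let $\tau\ge\tau_0$, and let $\phi$ satisfy \eqref{weight} on $I$. Suppose $u\in L^2(I;H^1_0(\Omega))$ vanishes near the endpoints of $I$ and on $I\times\omega_0$, and $Pu=f+\dv F$ in $I\times\Omega$. Then
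\[
N_\phi(u)\le CN'_\phi(f,F).
\]
\end{theorem}

\begin{proof}
Multiplying $f$ and $F$ by a cutoff in $t$, we may assume that they too vanish near the endpoints of $I$.

Near each point of $\bar\Omega\setminus\omega_0$ we can complete $y_n=\psi(x)$ to a $C^2$ coordinate system in which $\Omega$ is given by $y_n>0$. Fix finitely many such charts that cover $\bar\Omega\setminus\omega_0$ and have bounded $C^2$ norms. In one of them put
\[
\mathcal J=|\det\partial_yx|,\qquad a_*=(\partial_xy)\,a\,(\partial_xy)^T,\qquad F_*=(\partial_xy)F .
\]
The equation becomes
\begin{equation}\label{inchart}
\partial_tu-\dv_y(a_*\nabla_yu)=f+(F_*+a_*\nabla_yu)\cdot\nabla_y\log\mathcal J+\dv_yF_* .
\end{equation}
The matrices $a_*$ satisfy \eqref{a} with a common constant. Let $\epsilon_0$ and $\beta:=\beta_0$ be the numbers that Propositions \ref{linear} and \ref{chart} attach to this constant.

With $\beta$ fixed, choose finitely many smooth functions $\chi_i(x)$ whose sum is $1$ on $\bar\Omega\setminus\omega_0$. We require the support of $\chi_i$ in $\bar\Omega$ to lie in a set $D_i$ which, in one of the charts, is the intersection of $\{y_n\ge0\}$ with a ball of diameter at most $1/\beta$.

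On $D_i$ the weight is $h(y_n)+k\cdot x(y)+\theta(t)$, with $h=\tau e^{\beta y_n}$. Let $\lambda_i=\inf_{D_i}h'$. Then $\tau\le\lambda_i\le C\tau$, and $h''=\beta h'$. So \eqref{local} holds with $\lambda=\lambda_i$, provided $\epsilon$ is small and $\tau\ge\beta$. The norms used in Proposition \ref{chart} are equivalent to the present ones, uniformly in $\tau$.

The function $\chi_iu$ solves an equation of the form \eqref{inchart}, with right side $f_i+\dv_yF_i$ where
\[
|f_i|\le C(|f|+|F|+|u|+|\nabla u|),\qquad|F_i|\le C(|F|+|u|).
\]
By Proposition \ref{chart} and \eqref{basic},
\[
N_\phi(\chi_iu)\le CN'_\phi(f,F)+C\tau^{-3/4}\|e^\phi D_\tau u\|_2 .
\]
Sum over $i$. The last term is finite and is at most $C\tau^{-1/2}N_\phi(u)$, so it is absorbed for large $\tau$.
\end{proof}

\section{Observability and the Control Problem}\label{s:control}

We use the spaces and notation of \S\ref{ss:coef}, and the constants $\beta,\epsilon$ of Theorem \ref{full}.

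\subsection{Absorbing the lower order terms}
We need the following result of Wolff \cite[Lemma 1]{Wol}.

\begin{lemma}\label{wolff}
Let $\nu$ be a nonzero finite positive measure on $\R^N$ with compact support. Put $d\nu_{\mathbf k}=e^{\mathbf k\cdot z}d\nu$, and let $\mathcal B\subset\R^N$ be a convex body. There are points $\mathbf k_j\in\mathcal B$ and pairwise disjoint convex sets $E_j$ such that
\[
\nu_{\mathbf k_j}(E_j)\ge\tfrac12\nu_{\mathbf k_j}(\R^N),\qquad\sum_j|E_j|^{-1}\ge C_N^{-1}|\mathcal B| .
\]
\end{lemma}

\begin{prop}\label{absorb}
There are $\tau_1,C\geq 1$ with the following property. Let $\tau\ge\tau_1$, and let $|\theta'|\le\epsilon\tau^2/2$ and $|\theta''|\le\tau^3$ on an interval $I\subset(0,T)$. Suppose that $u$ is in the energy space, vanishes near the endpoints of $I$ and on $I\times\omega_0$, and satisfies $Lu=f+\dv F$. Then there are $k,k_0$, depending on $u$, with $|k|\le\epsilon\tau$ and $|k_0|\le\epsilon\tau^2/100$, such that
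\[
N_\phi(u)\le CN'_\phi(f,F)\qquad\text{for}\quad\phi=\tau e^{\beta\psi}+\theta(t)+k\cdot x+k_0t .
\]
\end{prop}

\begin{proof}
Theorem \ref{full} applies to each of these weights and gives
\begin{equation}\label{start}
N_\phi(u)\le CN'_\phi(f,F)+CN'_\phi(b\cdot\nabla u+Vu,\ cu).
\end{equation}
Split the coefficients as in \eqref{split}, with $\eta$ to be chosen. By \eqref{basic}, the bounded parts contribute at most $CM\tau^{-1/2}N_\phi(u)$. The term $V^\sharp u$ contributes at most $C\eta N_\phi(u)$. By \eqref{dual} and H\"older's inequality,
\begin{equation}\label{drift}
N'_\phi(b^\sharp\cdot\nabla u,\ c^\sharp u)\le C\|e^\phi WD_\tau u\|_{X_0'}+C\eta\|e^\phi u\|_{X_0}.
\end{equation}

We choose the weight so as to control the first term on the right, and we may assume that $WD_\tau u\not\equiv0$. Let $\mathcal B$ be the set of all allowed $\mathbf k=(k_0,k)$ under (H1). Under (H2) take $k_0=0$, and let $\mathcal B$ be the set of all allowed $\mathbf k=k$. In both cases $|\mathcal B|\approx\tau^d$.

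Put $p_0=\frac{2d}{d+2}$ and $\phi_0=\tau e^{\beta\psi}+\theta$, and define a measure in the variable $z$ by
\[
\nu(E)=\|\one_Ee^{\phi_0}WD_\tau u\|_{X_0'}^{p_0}.
\]
It is finite, because $W\in L^d$ and $D_\tau u\in L^2$. Apply Lemma \ref{wolff} to $\nu$ and $p_0\mathcal B$. Since the sets $E_j$ are disjoint,
\[
\inf_j\Big(|E_j|\int_{E_j}W^d\,dz\Big)\sum_j|E_j|^{-1}\le\eta^d .
\]
Hence there are $\mathbf k\in\mathcal B$ and a set $E$ such that, with $\phi=\phi_0+\mathbf k\cdot z$,
\begin{equation}\label{select}
\|e^\phi WD_\tau u\|_{X_0'}\le2\|\one_Ee^\phi WD_\tau u\|_{X_0'},\qquad\tau|E|^{1/d}\|W\|_{L^d(E)}\le C\eta .
\end{equation}

By the definition of $N_\phi$, we have $e^\phi D_\tau u\le U_1+U_2$ with $\|U_1\|_2+\tau^{-1}\|U_2\|_{X_0}\le CN_\phi(u)$. H\"older's inequality in $z$ and \eqref{select} give
\[
\|e^\phi WD_\tau u\|_{X_0'}\le2\|W\|_{L^d}\|U_1\|_2+2|E|^{1/d}\|W\|_{L^d(E)}\|U_2\|_{X_0}\le C\eta N_\phi(u).
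\]
For this weight, \eqref{start} and \eqref{drift} become
\[
N_\phi(u)\le CN'_\phi(f,F)+C(\eta+M\tau^{-1/2})N_\phi(u),
\]
where $C$ is independent of $\eta$, $M$, $\tau$ and $u$. Also $N_\phi(u)$ is finite. Choose $\eta$ small, which fixes $M$, and then choose $\tau_1$ large.
\end{proof}

\subsection{An estimate on short time intervals}

\begin{lemma}\label{short}
There are $C_0,\delta_*>0$ such that every solution of $Lu=0$ on an interval $I=(t_-,t_+)\subset(0,T)$ of length $\delta\le\delta_*$ satisfies
\[
\|u(t_+)\|_{L^2(\Omega)}\le e^{C_0/\delta}\|u\|_{L^2(I\times\omega)}+e^{-1/\delta}\|u(t_-)\|_{L^2(\Omega)} .
\]
\end{lemma}

\begin{proof}
Translate time so that $I=(-\delta/2,\delta/2)$. Let $\tau=K_1/\delta$, with $K_1\ge1$ to be chosen, and let $\theta(t)=-\epsilon\tau^2t^2/(2\delta)$. Then $|\theta'|\le\epsilon\tau^2/2$ and $|\theta''|\le\tau^3$ on $I$.

Take $\chi_1\in C_0^\infty(I)$ with $\chi_1=1$ for $|t|\le\delta/3$ and $|\chi_1'|\le C/\delta$. Take a smooth $\chi_2(x)$ that vanishes on $\omega_0$ and equals $1$ outside a compact subset of $\omega$. Then
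\[
L(\chi_1\chi_2u)=\chi_1'\chi_2u+\chi_1u\big(\dv(a\nabla\chi_2)+(b+c)\cdot\nabla\chi_2\big)-2\dv(\chi_1u\,a\nabla\chi_2).
\]
All terms on the right except the first are supported in $I\times\omega$. Since $a$ is Lipschitz in $x$, and $b,c$ multiply $L^2$ into $X_0'$, their $N'_\phi$ norm is at most $C\tau e^{\sup\phi}\|u\|_{L^2(I\times\omega)}$.

Apply Proposition \ref{absorb} to $\chi_1\chi_2u$. For any weight that it may select, we have $|\tau e^{\beta\psi}+k\cdot x|\le C_1\tau$ with $C_1$ independent of $K_1$, and $|k_0t|\le\epsilon K_1\tau/200$. Moreover
\[
\theta\ge-\frac{\epsilon K_1\tau}{72}\ \text{ on }I':=\Big(-\frac\delta6,\frac\delta6\Big),\qquad\theta\le-\frac{\epsilon K_1\tau}{18}\ \text{ on }\operatorname{supp}\chi_1' .
\]
Since $\frac1{18}-\frac1{72}-\frac1{100}>\frac1{40}$, we obtain
\[
\|u\|_{L^2(I'\times\Omega)}\le C\tau^2\Big(e^{(2C_1+\epsilon K_1)\tau}\|u\|_{L^2(I\times\omega)}+e^{(2C_1-\epsilon K_1/40)\tau}\|u\|_{L^2(I\times\Omega)}\Big).
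\]
Fix $K_1$ so that $\epsilon K_1/40\ge2C_1+2$. By \eqref{energy},
\[
\|u(t_+)\|_{L^2}\le C\delta^{-1/2}\|u\|_{L^2(I'\times\Omega)},\qquad\|u\|_{L^2(I\times\Omega)}\le C\|u(t_-)\|_{L^2}.
\]
For small $\delta$ the powers of $\tau$ are absorbed by the exponentials, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For (a) we iterate Lemma \ref{short} along a geometric sequence of intervals, as in Miller \cite{Mil}. Define $\varrho\in(0,1)$ by $\varrho/(1-\varrho)=C_0+1$, and put
\[
\delta_0=\min\big(\delta_*,(1-\varrho)(t_1-t_0)\big),\qquad\delta_j=\varrho^j\delta_0 .
\]
The times $s_0=t_1$ and $s_{j+1}=s_j-\delta_j$ all exceed $t_0$. With $\mathcal O=\|u\|_{L^2((t_0,t_1)\times\omega)}$, Lemma \ref{short} gives
\[
\|u(s_j)\|_{L^2}\le e^{C_0/\delta_j}\mathcal O+e^{-1/\delta_j}\|u(s_{j+1})\|_{L^2}.
\]
The norms $\|u(s_j)\|_{L^2}$ are bounded, and $\sum_{i<j}\delta_i^{-1}=(C_0+1)(\delta_j^{-1}-\delta_0^{-1})$. Therefore
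\[
\|u(t_1)\|_{L^2}\le\mathcal O\sum_{j\ge0}\exp\Big(\frac{C_0}{\delta_j}-\sum_{i<j}\frac1{\delta_i}\Big)=\mathcal O\,e^{(C_0+1)/\delta_0}\sum_{j\ge0}e^{-1/\delta_j}.
\]
The last sum is at most $\sum\delta_j\le T$. This proves (a).

For (b), consider the transpose
\[
L^t=-\partial_t-\dv(a\nabla\,\cdot\,)-\dv(b\,\cdot\,)-c\cdot\nabla+V .
\]
After reversing time it satisfies the same hypotheses as $L$. So (a) bounds $\|v(t_0)\|_{L^2}$ by $Ce^{C/(t_1-t_0)}\|v\|_{L^2((t_0,t_1)\times\omega)}$ for every solution of $L^tv=0$. By the Hahn--Banach and Riesz theorems there is $g$, with the stated bound, such that for all these $v$
\[
\int_{t_0}^{t_1}\!\!\int_\omega gv=-\int_\Omega y_0\,v(t_0).
\]
Pairing the equation $Ly=\one_\omega g$ with $v$ gives $\int_\Omega y(t_1)v(t_1)=0$. Since $v(t_1)\in L^2(\Omega)$ is arbitrary, $y(t_1)=0$. \qed

\section{Appendix}

We show here that the exponents for $V$ cannot be lowered. Take $a=I$ and $b=c=0$, and suppose that $\Omega\setminus\bar\omega$ is nonempty.

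For $n\ge3$ and $p<n/2$, Koch and Tataru \cite{KT2} constructed a nonzero compactly supported solution of $\Delta u=Vu$ with $V\in L^p$. After a dilation and a translation its support lies in $\Omega\setminus\bar\omega$. It is then a stationary solution of $Lu=0$ that vanishes on $\omega$, so Theorem \ref{main}(a) fails.

Now let $\frac2r+\frac np>2$. Let $u_0>0$ be the solution of the Dirichlet heat equation whose initial value is the first eigenfunction. Fix $x_0\in\Omega\setminus\bar\omega$ and an integer $N\ge3$, and put
\[
w=(T-t)^{-n}\Big(1-\frac{R|x-x_0|^2}{T-t}\Big)_+^N ,
\]
with $R$ so large that the support of $w(t)$ stays in a compact subset of $\Omega\setminus\bar\omega$. Then
\[
|(\partial_t-\Delta)w|\le C(T-t)^{-1-2n/N}w^{1-2/N}.
\]
The function $u=u_0+w$ solves $Lu=0$ for $t<T$, with $V=-(\partial_tw-\Delta w)/u$. Since $u_0$ is bounded below on the support of $w$,
\[
\|V(t)\|_{L^p}\le C(T-t)^{-1-2n/N+n/(2p)}.
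\]
Thus $V\in L^r_tL^p_x$ when $N$ is large. The solution $u$ is bounded on $(0,T)\times\omega$, while $\|u(t_1)\|_{L^2}\to\infty$ as $t_1\to T$. So Theorem \ref{main}(a) fails, and so does the energy estimate \eqref{energy}.

\end{document}
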